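\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\mathrm{s}}
\newcommand{\ro}{\mathrm{r}}
\numberwithin{equation}{section}
\title{Uniform estimates for twin almost primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For fixed even $h\ne0$ we prove an asymptotic formula for the number of $n\le x$ such that $n$ has $k$ prime factors and $n+h$ has $l$ prime factors. It holds throughout the Sathe--Selberg range as soon as one of $k,l$ tends to infinity, however slowly. The other may equal $1$. For bounded $k,l$ we obtain the expected order of magnitude once $\max(k,l)\ge 9$. The proof rests on a bilinear estimate with an explicit logarithmic saving, which we derive from the matrix Chernoff inequality.
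\end{abstract}

\section{Introduction}
Fix a nonzero integer $h$ and $\delta\in(0,1)$. For large $x$, let $n_x$ be a uniformly random integer in $(|h|,x]$, and let $\Omega$ count prime factors with multiplicity. We study the joint law of $\Omega(n_x)$ and $\Omega(n_x+h)$.

Let $c_q$ be the Ramanujan sum, let $\lambda_r(q)=\sum_{d\mid q}\mu(q/d)r^{\Omega(d)}$, and define the entire function
\begin{equation}
\Sing_h(r,s):=\sum_{q\ge1}\frac{c_q(h)\lambda_r(q)\lambda_s(q)}{\varphi(q)^2}.
\end{equation}
Its Euler factor at $p\nmid h$ is $1-(r-1)(s-1)/(p-1)^2$, and $\Sing_h(0,0)$ is the Hardy--Littlewood constant for prime pairs. Everywhere below,
\[
1\le k,l\le(2-\delta)\log\log x,\qquad r:=\frac{k-1}{\log\log x},\qquad s:=\frac{l-1}{\log\log x}.
\]
Constants may depend on $h$ and $\delta$. We begin with two consequences of the main theorem and its proof.

\begin{cor}\label{cor:point}
Let $h$ be even. As $\max(k,l)\to\infty$,
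\[
\PP(\Omega(n_x)=k,\ \Omega(n_x+h)=l)\sim \Sing_h(r,s)\,\PP(\Omega(n_x)=k)\,\PP(\Omega(n_x)=l).
\]
If $\max(k,l)\ge9$ and $x$ is large, then both sides are
\[
\asymp\frac{(\log\log x)^{k+l-2}}{(k-1)!\,(l-1)!\,(\log x)^2}.
\]
\end{cor}

For instance, for every $k\ge9$ and every $l\ge1$ there are infinitely many $n$ with $\Omega(n)=k$ and $\Omega(n+2)=l$.

\begin{cor}\label{cor:tv}
The total variation distance between $(\Omega(n_x),\Omega(n_x+h))$ and a pair of independent copies of $\Omega(n_x)$ is $O(1/\log\log x)$.
\end{cor}

The main theorem makes no assumption on the parity of $h$.

\begin{thm}\label{thm:main}
Uniformly in $k$ and $l$,
\begin{equation}\label{eq:main}
\left|\frac{\PP(\Omega(n_x)=k,\ \Omega(n_x+h)=l)}{\PP(\Omega(n_x)=k)\,\PP(\Omega(n_x)=l)}-\Sing_h(r,s)\right|\le C\left(e^{-c\max(k,l)}+\frac1{\log\log x}\right).
\end{equation}
\end{thm}

\begin{remark}
One expects \eqref{eq:main} to hold without the term $e^{-c\max(k,l)}$. For $k=l=1$ that would be the Hardy--Littlewood conjecture. We obtain no asymptotic formula for any fixed pair $(k,l)$. Our argument needs one of the two integers to have eight small prime factors, and this term accounts for the integers that lack them.
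\end{remark}

\subsection{Previous works on local laws}
Sathe and Selberg found the asymptotics of $\PP(\Omega(n_x)=k)$ in our range \cite[Ch.~II.6]{Ten15}. Elboim and Gorodetsky \cite{EG20} proved a version over $\mathbb F_q[T]$ that is uniform in $q$, taking as main term a simpler probability times an Euler product. The shape of \eqref{eq:main} follows theirs. We work only over the integers.

For pairs, upper bounds of the expected order (with distinct prime factors) are due to Goudout and Tenenbaum; see \cite{Ten18}. Lower bounds meet the parity problem. Chen's theorem \cite{Che73}, for example, gives $\Omega(p+2)\le2$ infinitely often but does not say which value occurs. Local limit theorems, which concern $k$ and $l$ near the mean, were studied by Tao and Ter\"av\"ainen \cite{TT25} and Andreevski \cite{And26}.

\subsection{Previous works on correlations}
Building on Helfgott and Radziwi{\l}{\l} \cite{HR21} and Pilatte \cite{Pil23}, OpenAI proved the two-point Chowla conjecture \cite{Ope26a} and the Poisson--Dirichlet law for $p-1$ \cite{Ope26b}. L\"u, Wang and Wu \cite{LWW26} and Lichtman \cite{Lic26} developed the latter method to bound $\sum\mu(p+2)$ and $\sum\mu(n)\mu(n+1)$. Walsh \cite{Wal26} evaluated shifted convolutions of divisor functions.

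The closest work known to us is \cite{Two26}. It treats multiplicative functions at shifted primes, finds the Sathe--Selberg constant for $p+2$, and counts primes $ad-\nu$ with $a$ a product of boundedly many small primes. The case $l=1$ of our results therefore overlaps with it. We claim as new the formula that is uniform in both $k$ and $l$, and its proof, which uses no result from these papers.

From \cite{Ope26b}, as explained in \cite{Lic26}, we take the reduction to a determinant equation, its splitting into major and minor arcs, and the idea of adjoining many auxiliary primes. The hard step there is a long analysis of closed paths, and we replace it. We put the auxiliary primes in the \emph{second} coordinate of each vector and leave a single small prime in the first. A shear then fixes everything except divisibility by that prime. The matrix to be bounded becomes a random submatrix of a fixed matrix, in the spirit of Rudelson and Vershynin \cite{RV07}. The normalization by degrees in \S\ref{sec:sample} is borrowed from Hsieh, Kothari and Mohanty \cite{HKM23}.

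\section{Preparation}
\subsection{Parameters}
The letter $\varpi$ denotes a prime, and $e(\theta)=e^{2\pi i\theta}$. Put
\[
L=\log x,\quad \LL=\log L,\quad \eta=\frac1{200},\quad z=2^{\lfloor L^{1-2\eta}\rfloor},\quad Z=\exp(L^{1-\eta}),\quad V_z=\prod_{\varpi\le z}\Big(1-\frac1\varpi\Big).
\]
We write $n=n_\sm n_\ro$, where $n_\sm$ is the $z$-smooth part of $n$. A quantity is \emph{negligible} if it is $O_B(xL^{-B})$ for every $B$.

For $1\le i\le8$, let $\mathcal I_i$ be the set of primes in $(2^{\lfloor L^{a_i}\rfloor},2^{\lfloor L^{b_i}\rfloor}]$, where $(a_i,b_i)=(i\eta/10,(i+1)\eta/10)$ for $i\le7$ and $(a_8,b_8)=(3\eta,4\eta)$. These sets are disjoint, and $\sum_{\varpi\in\mathcal I_i}1/\varpi\ge\eta\LL/11$.

By Stirling's formula, with $\varrho=k/\LL$,
\begin{equation}\label{eq:pi}
\pi_k:=\frac{\LL^{k-1}}{L\,(k-1)!}\asymp k^{-1/2}\varrho^{1-k}L^{\varrho-1}.
\end{equation}
In particular $\pi_k\gg L^{-1}$ always, and $\pi_k\gg L^{-1/2}$ if $k\ge\LL$.

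\subsection{Almost primes}
\begin{lem}\label{lem:ss}
There is a function $H$, analytic in $|r|<2$ and positive on $[0,2)$, with the following property. For fixed $B$ and any interval $I\subseteq[xL^{-B},3x]$ of length $|I|\ge xL^{-B}$,
\[
\#\{n\in I:\Omega(n)=k\}=|I|\,\pi_k\big(H(r)+O(1/\LL)\big).
\]
\end{lem}
\begin{proof}
The Selberg--Delange method expands $\sum_{n\le X}w^{\Omega(n)}$ to any order in $1/\log X$, uniformly for $|w|\le2-\delta$. Subtract the expansions at the endpoints of $I$ and extract the coefficient of $w^k$ as in \cite[Ch.~II.6]{Ten15}.
\end{proof}

\begin{lem}\label{lem:upper}
Let $l\le k$.
\begin{enumerate}
\item[(a)] For each $i$, the number of $n\in(x,2x]$ with $\Omega(n)=k$ and no prime factor in $\mathcal I_i$ is $\ll e^{-ck}\pi_kx$. Among them, $\ll e^{-ck}\pi_k\pi_lx$ have $\Omega(n+h)=l$.
\item[(b)] If $0\le j\le8$ and $x^{1/3}\le X\le3x$, then $\#\{n\le X:\Omega(n)=k-j\}\ll\LL^2\pi_kX$.
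\item[(c)] If $p\in[x^{1/3},x^{2/3}]$ is prime, the number of $n\in(x,2x]$ with $\Omega(n)=k$, $p\mid n+h$ and $\Omega((n+h)/p)\in\{l-1,l\}$ is $\ll\LL^4\pi_k\pi_lx/p$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F_1,F_2$ be completely multiplicative with $0\le F_i(\varpi)\le2-\delta$, and put $E_i=\exp(\sum_{\varpi\le x}(F_i(\varpi)-1)/\varpi)$. For $p=1$ or $p$ as in (c),
\begin{equation}\label{eq:nt}
\sum_{n\le X}F_1(n)\ll E_1X,\qquad \sum_{\substack{x<n\le2x,\ p\mid n+h\\ \Omega(n),\,\Omega(n+h)\le3\LL}}F_1(n)F_2\Big(\frac{n+h}p\Big)\ll E_1E_2\frac xp .
\end{equation}
The first bound is \cite[Thm.~III.3.5]{Ten15}. The second is the theorem of Nair and Tenenbaum \cite[Thm.~1]{NT98} for two linear forms, except that their theorem requires $F_i(n)\ll n^{\epsilon}$ for a small fixed $\epsilon$, and no fixed prime divisor.

To arrange both, take a large constant $C$. Fix the $C$-smooth parts $d_1,d_2\le L^{O(1)}$ of $n$ and $n+h$, and one of the $O(1)$ possible classes of $n$ modulo $[d_1,d_2]\prod_{\varpi\le C}\varpi$. The two cofactors are then linear forms with bounded nonzero resultant and no prime factor up to $C$, in a variable whose range has length at least $x^{1/4}$. They contribute $\ll F_1(d_1)F_2(d_2)E_1E_2x/(p[d_1,d_2])$. This is summable, since $(d_1,d_2)\mid h$ and $F_i(2)\le 2-\delta$.

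Parts (b) and (c) follow from \eqref{eq:pi} and \eqref{eq:nt} with $F_1=(k/\LL)^\Omega$ and $F_2=(l/\LL)^\Omega$. For (a), let $F_1(\varpi)$ be $0$ on $\mathcal I_i$, $\max(1,k/\LL)$ for $\varpi>x^{1/2k}$, and $k/\LL$ otherwise. Every $n$ being counted has a prime factor above $x^{1/2k}$, so $F_1(n)\ge(k/\LL)^{k-1}$. Moreover $(k/\LL)^{1-k}E_1\ll k^{3/2}e^{-\eta k/11}\pi_k$. Define $F_2$ in the same way from $l$, but without the zero values. Then $(l/\LL)^{1-l}E_2\ll k^{3/2}\pi_l$, and (a) follows.
\end{proof}

\subsection{Primes}
\begin{lem}\label{lem:pnt}
Let $z\le N\le x$, $q\le\exp(L^\eta)$ and $(b,q)=1$.
\begin{enumerate}
\item[(a)] For $N\le N'\le2N$,
\[
\sum_{\substack{N<\varpi\le N'\\ \varpi\equiv b\ (q)}}1=\frac1{\varphi(q)}\int_N^{N'}\frac{1-\one_{q_1\mid q}\chi_1(b)v^{-\varsigma}}{\log v}\,dv+O\big(N\exp(-L^{1/3})\big).
\]
Here $\varsigma\in(0,1)$ and the real primitive character $\chi_1$, of conductor $q_1>L^{30}$, depend only on $x$. The term with $\chi_1$ may be absent.
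\item[(b)] If $\exp(L^\eta)\le T\le\exp(L^{1/5})$ and $2T\le|t|\le x^2$, then $\sum_{N<\varpi\le2N,\ \varpi\equiv b\,(q)}\varpi^{it}\ll NT^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is the Landau--Page theorem \cite[Ch.~20]{Dav00}. By Siegel's theorem, an exceptional character of conductor at most $L^{30}$ can be absorbed in the error. For (b), expand in characters and apply Perron's formula truncated at height $T$. The Vinogradov--Korobov region \cite{Kha24} lets us move the contour to real part $1-L^{-7/10}$.
\end{proof}

From now on, $\varepsilon$ is a Haar random element of $\prod_\varpi\ZZ_\varpi^\times$.

\begin{lem}\label{lem:bv}
Let $G=\one_{\mathcal I_8}*G'$ with $|G'|\le1$. With $\mathcal J$ ranging over subintervals of $(x,2x]$, the sum
\[
\sum_{q\le2\sqrt x/Z}\tau(q)\max_{\mathcal J}\Big|\sum_{n\in\mathcal J}G(n)\big(\one_{q\mid n+h}-\PP(q\mid\varepsilon n+h)\big)\Big|
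\]
is negligible.
\end{lem}
\begin{proof}
If $d=(h,q)$, then $\PP(q\mid\varepsilon n+h)=\one_{(n,q)=d}/\varphi(q/d)$. So the claim concerns the distribution of $G(d\,\cdot)=\one_{\mathcal I_8}*G'(d\,\cdot)$ in a reduced class modulo $q/d$. Cut both variables into intervals of ratio $1+L^{-B'}$ and apply the Bombieri--Vinogradov theorem for convolutions \cite[Thm.~17.4]{IK04}. Its hypothesis follows from the Siegel--Walfisz theorem, because $\log\varpi\ge L^\eta$ on $\mathcal I_8$. The weight $\tau(q)$ is removed by Cauchy--Schwarz.
\end{proof}

\subsection{Dirichlet polynomials}
For a sequence $a$ supported on $[1,X]$, write $\tilde a(t)=\sum a_nn^{it}$ and $\|a\|^2=\sum|a_n|^2$. If $\mathcal S\subseteq[-T,T]$ is $1$-separated, then by \cite[Thms.~9.1, 9.4 and 9.6]{IK04},
\begin{gather}
\int_{-T}^T|\tilde a(t)|^2dt\ll(T+X)\|a\|^2,\qquad \sum_{t\in\mathcal S}|\tilde a(t)|^2\ll(T+X)\log(2X)\|a\|^2,\label{eq:mvt}\\
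\sum_{t\in\mathcal S}|\tilde a(t)|^2\ll(X+|\mathcal S|\sqrt T)\log(2T)\|a\|^2.\label{eq:hm}
\end{gather}

\begin{lem}\label{lem:mellin}
If $a$ is supported on $n\asymp X$ and $1\le T_0\le T_1$, then
\[
\int_{T_0\le X|\zeta|\le T_1}\Big|\sum_na_ne(n\zeta)\Big|^2d\zeta\ll\frac1X\int_{cT_0\le|t|\le T_1/c}|\tilde a(t)|^2dt+\frac{(\sum|a_n|)^2}{XT_0}.
\]
\end{lem}
\begin{proof}
Take $W\in C_c^\infty(0,\infty)$ with $W(n/X)=1$ on the support of $a$. By Mellin inversion,
\[
\sum_na_ne(n\zeta)=\frac1{2\pi}\int\tilde a(t)\int W(v/X)e(v\zeta)v^{-1-it}\,dv\,dt.
\]
For $t$ outside the stated range, the inner integral is $\ll(|t|+X|\zeta|)^{-2}$ by partial integration. This gives the second term. The other $t$ contribute the Fourier transform of $W(v/X)v^{-1}\int\tilde a(t)v^{-it}dt$, and two applications of Plancherel's theorem give the first term.
\end{proof}

\subsection{Random submatrices}
For matrices, $\|\cdot\|$ is the operator norm.

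\begin{lem}\label{lem:sample}
Let $\mathcal P,\mathcal P'$ be disjoint sets of primes in $(P,2P]$, and let $R\ge3\log P$ be an integer. Let $B$ be a matrix with at most $e^R$ rows and columns, whose absolute row and column sums are at most $P$. Suppose the rows are partitioned into classes $(p,\xi)$ with $p\in\mathcal P$ and $\xi\in\ZZ/p\ZZ$, and the columns likewise using $\mathcal P'$.

Suppose any single class of rows, or of columns, forms a submatrix of norm at most $b_1$, and any row class and column class meet in a submatrix of norm at most $b_2$. Let $\Lambda\ge P^{-2}$ satisfy
\[
\Lambda^2\ge P^{-2}\|B\|^2+RP^{-1}b_1^2+R^2b_2^2.
\]
For $g\in\ZZ$, let $B_g$ be the submatrix formed by all row and column classes $(p,g\bmod p)$. If $Y\ge P^{6R}$ is an integer, then $\|B_g\|\ll\Lambda$ for all but $e^{-5R}Y$ integers $0\le g<Y$.
\end{lem}
\begin{proof}
Let $X_p$ be independent positive semidefinite matrices of size at most $e^R$, with $\|X_p\|\le b$ and $\|\sum\EE X_p\|\le\mu$. The matrix Chernoff inequality \cite[Thm.~1.1]{Tro12} gives $\PP(\|\sum X_p\|\ge t)\le e^{R-t/b}$ for $t\ge e^2\mu$. So $\|\sum X_p\|$ has $L^R$-norm $\ll\mu+Rb$.

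First choose the residues $\xi_p$ independently and uniformly. For a matrix $S$ with row classes $S_{p,\xi}$, take $X_p=S_{p,\xi_p}^*S_{p,\xi_p}$. It follows that the squared norm of the chosen rows of $S$ has $L^R$-norm
\[
\ll P^{-1}\|S\|^2+R\max_{p,\xi}\|S_{p,\xi}\|^2.
\]
Use this for the choice of columns, with the chosen rows held fixed. Then use it for the choice of rows, both in $B$ and in each column class of $B$. There are at most $e^R$ column classes, so the maximum over them costs a factor $e$. The resulting submatrix $B_\xi$ therefore satisfies $\EE\operatorname{tr}(B_\xi B_\xi^*)^R\le(C\Lambda)^{2R}$.

Now $\operatorname{tr}(B_gB_g^*)^R$ is a sum over closed walks of length $2R$. Each term is a product of entries times the indicator that $g$ lies in some residue class, possibly empty. Averaging over $g$ instead of $\xi$ changes the mean of each indicator by at most $1/Y$. The total change is at most $e^RP^{2R}/Y\le e^R\Lambda^{2R}$. Markov's inequality completes the proof.
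\end{proof}

\section{A bilinear estimate}
For $1\le i\le8$, let $\mathcal P_i\subseteq\mathcal I_i$ be the set of primes in $(P_i,2P_i]$, where $P_i$ is a power of $2$. Let $\mathcal U=\mathcal P_1\cdots\mathcal P_7$ and $\mathcal A=\mathcal U\mathcal P_8$ be the product sets, and put
\[
U=P_1\cdots P_7,\qquad P=P_8,\qquad A=UP,\qquad Q=U^3.
\]
Then $\log Q\le L^\eta$ and $L^{3\eta}\ll\log P\le L^{4\eta}$. Thus $P_1$ exceeds every fixed power of $L$, $P$ exceeds every fixed power of $Q$, and $z$ exceeds every fixed power of $P$.

Let $z\le N\le\sqrt x/Z^3$ and $M=x/N$, and let $\mathcal N$ be the set of primes in $(N,2N]$. Divide $(M/4,4M]$ into $\lceil L^{30}\rceil$ equal intervals, called \emph{cells}.

\begin{prop}\label{prop:bil}
Let $\alpha$ be real and supported on $(M/4,4M]$, with $|\alpha|\le2$. Assume that
\begin{enumerate}
\item[(i)] $\sum_{m\in\mathcal C,\ m_\sm=b}\alpha_m=0$ for every cell $\mathcal C$ and every $b$;
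\item[(ii)] $\sum_{m\equiv b\,(q)}\alpha_m^2\le\rho M/q$ whenever $(b,q)=1$ and $q\in\{1\}\cup\mathcal U\mathcal N$.
\end{enumerate}
Put $f=\alpha*\one_{\mathcal N}$. Then for all complex $|\beta_a|\le1$,
\[
\sum_d\Big|\sum_{a\in\mathcal A}\beta_af(ad+h)\Big|^2\ll Ax\big(\rho L^{-9/2+36\eta}+L^{-10}\big).
\]
\end{prop}

The rest of this section proves the proposition. An error $O(AxL^{-10})$ is called \emph{acceptable}.

\subsection{Dissection}
Note that $|f|\le L$. Expand the square, with variables $a,b$. There are $\ll A^2/P_1$ pairs with $(a,b)>1$, so their contribution is acceptable.

Colour the primes red or blue at random. The probability that all primes of $a$ are red and all primes of $b$ are blue is $2^{-16}\one_{(a,b)=1}$. It therefore suffices to bound, for a fixed colouring,
\begin{equation}\label{eq:S}
\sum_{a,b,y,y'}\beta_a\beta'_bf(y)f(y')\one_{t=0},\qquad t:=b(y-h)-a(y'-h),
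\end{equation}
where $\beta$ and $\beta'$ are $1$-bounded and supported on red and blue elements of $\mathcal A$ respectively.

Let $\mathfrak M(\lambda)$ be the set of $\theta\in\mathbb R/\ZZ$ within $\lambda Q/A$ of a fraction with denominator at most $Q$. Put
\[
\kappa(t)=\Big(1-\frac{|t|}A\Big)_+\int_{\mathfrak M(1)}e(t\theta)\,d\theta=\int_0^1\psi(\theta)e(t\theta)\,d\theta.
\]
Then $\kappa\ll Q^3/A$. Since $\psi$ is the convolution of $\one_{\mathfrak M(1)}$ with a Fej\'er kernel,
\begin{equation}\label{eq:psi}
0\le\psi\le1,\qquad 1-\psi\ll1/Q\ \text{ on }\mathfrak M(1/2),\qquad\psi\ll1/Q\ \text{ off }\mathfrak M(2).
\end{equation}
In \eqref{eq:S} we write $\one_{t=0}=\kappa(t)+(\one_{t=0}-\kappa(t))$.

\subsection{The major arcs}
Let $\Phi(\theta)=\sum_{a,y}\beta_af(y)e(a(y-h)\theta)$. An integer of size $O(Ax)$ has at most $L^8$ divisors in $\mathcal A$, so $\int_0^1|\Phi|^2\ll AxL^{10}$. By \eqref{eq:psi} and Cauchy--Schwarz, the contribution of $\kappa$ is acceptable once we show, for every $1$-bounded $\beta$, that
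\begin{equation}\label{eq:major}
\sum_{q\le Q}\ \sum_{\substack{j\bmod q\\(j,q)=1}}\ \int_{|\zeta|\le2Q/A}|\Phi(j/q+\zeta)|^2d\zeta\ll AxL^{-10}.
\end{equation}

\emph{The range $Ax|\zeta|\ge P$.} Write $y=mn$. Remove $e(-ah\zeta)$ by partial summation in $a$, and split $a,m,n$ into classes modulo $q$. Together with the sum over $j/q$, this loses a factor $O(Q^{10})$. By Lemma~\ref{lem:mellin}, it suffices to prove
\begin{equation}\label{eq:dp}
\int_{cP\le|t|\le T}|\tilde\beta(t)\tilde\alpha(t)\tilde\nu(t)|^2dt\ll(Ax)^2Q^{-11},\qquad T\asymp Qx,
\end{equation}
for bounded $\alpha,\beta$, where $\nu$ is the indicator of a residue class in $\mathcal N$.

We split the frequencies as in \cite{MR16}. By \eqref{eq:mvt}, those with $|\tilde\beta(t)|\le AQ^{-7}$ contribute $\ll A^2Q^{-14}\cdot Qx^2L^2$. Let $\mathcal S$ be a $1$-separated set of the remaining $t$, and let $i=\lceil\log T/\log A\rceil$. The coefficients of $\tilde\beta^i$ are at most $(i!)^8$, and their absolute values sum to at most $A^i$. Hence \eqref{eq:mvt} gives
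\[
|\mathcal S|\ll L(2^8i^8Q^{14})^i\le\exp(O(L^{1-2\eta}))\le Z.
\]
So $|\mathcal S|\sqrt T\le M$, and \eqref{eq:hm} gives $\sum_{\mathcal S}|\tilde\alpha|^2\ll M^2L$. Also $\tilde\nu(t)\ll NP^{-1/4}$ by Lemma~\ref{lem:pnt}(b). These $t$ contribute $\ll(Ax)^2LP^{-1/2}$, which proves \eqref{eq:dp}.

\emph{The range $\lambda:=Ax|\zeta|\le P$.} Write $q=q_0q'$ with $q_0=(am,q)$. Lemma~\ref{lem:pnt}(a) and partial summation give
\[
\sum_{n\in\mathcal N}e\big(amn(j/q+\zeta)\big)=\frac{\mu(q')W_0(am\zeta)-\mathfrak g_{q'}\chi_1(jam/q_0)W_1(am\zeta)}{\varphi(q')}+O(NP^{-5}).
\]
Here $W_i(\omega)=\int_N^{2N}e(\omega v)v^{-i\varsigma}dv/\log v\ll N/(1+N|\omega|)$ for $i=0,1$, and $\mathfrak g_{q'}$ is a Gauss sum with $|\mathfrak g_{q'}|^2\le q_1\one_{q_1\mid q'}$. The error term is acceptable.

Let $X_0(a)$ and $X_1(a)$ be the sums of $\alpha_mW_0(am\zeta)$ and $\alpha_m\chi_1(am/q_0)W_1(am\zeta)$ over $m$ with $(am,q)=q_0$. This condition depends only on $m_\sm$, and it forces $q_0/(a,q_0)$ to divide $m$. On a cell, $W_0(am\zeta)$ varies by $O(N\lambda L^{-30})$. Using (i), we get
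\[
X_0(a)\ll\frac{x(a,q_0)}{q_0}\min\Big(\frac1{1+\lambda},\frac\lambda{L^{30}}\Big),\qquad X_1(a)\ll\frac{x(a,q_0)}{q_0(1+\lambda)}.
\]
For any numbers $X(a)$, orthogonality gives $\sum_{j\bmod q}|\sum_ae(-ahj/q)X(a)|^2\ll A\sum_a|X(a)|^2$. Also $\sum_a(a,q_0)^2/q_0^2\ll A\tau(q_0)/q_0$. After Cauchy--Schwarz over $q_0\mid q$ and integration in $\zeta$, the present range contributes
\[
\ll Ax\sum_{q_0,q'\le Q}\frac{\tau(q_0)^2\tau(q')}{q_0\,\varphi(q')^2}\big(L^{-15}+q_1\one_{q_1\mid q'}\big)\ll AxL^4\big(L^{-15}+q_1^{-1/2}\big).
\]
This proves \eqref{eq:major}.

\subsection{The determinant matrix}
In \eqref{eq:S} write $b=pu'$, $a=p'u$, $y=mn'$ and $y'=m'n$. Here $u,u'\in\mathcal U$ and $n,n'\in\mathcal N$, while $p$ and $p'$ lie in the sets $\mathcal P$ and $\mathcal P'$ of blue and red primes of $\mathcal P_8$. With $v=(pm,un)$ and $v'=(p'm',u'n')$,
\begin{equation}\label{eq:t}
t=\det(v,v')-h\sigma,\qquad\sigma:=pu'-p'u.
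\end{equation}
Note that $0<|h\sigma|\ll A$.

We now forget that $p$ divides the first coordinate. Let $\mathcal V=\ZZ\times\mathcal U\mathcal N$ and $V=UN$. A vector $v=(v_1,v_2)\in\mathcal V$ determines $u$ and $n$. Define matrices $E$ and $K$, with rows $(v,p)\in\mathcal V\times\mathcal P$ and columns $(v',p')\in\mathcal V\times\mathcal P'$, by
\[
E=\beta_{p'u}\beta'_{pu'}\one_{t=0},\qquad K=\beta_{p'u}\beta'_{pu'}\kappa(t),
\]
where $t$ is given by \eqref{eq:t}. Nonzero entries have $(u,u')=1$ and $\det(v,v')\ll A$. Let $F(v,p)=\alpha_{v_1/p}$ if $p\mid v_1$, and $F(v,p)=0$ otherwise. It remains to bound $\langle F,(E-K)F\rangle$.

Both matrices are invariant under the \emph{shears} $(v_1,v_2)\mapsto(v_1+gv_2,v_2)$, $g\in\ZZ$. By an \emph{orbit} we mean an orbit under shears.

For a large constant $C$, let $\mathcal R_v=\{w\in\mathbb R^2:|w_2|\le CV,\ |\det(v,w)|\le CA\}$. It has area $\asymp A$. Call $v$ \emph{regular} if $P^{-3/4}\mathcal R_v$ contains no nonzero integer point. In that case Minkowski's second theorem gives a basis of $\ZZ^2$ in which the integer points of $\mathcal R_v$ have coordinates $|x_i|\le X_i$, where
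\begin{equation}\label{eq:box}
X_1X_2\ll A,\qquad 1\le X_1,X_2\ll P^{3/4}.
\end{equation}
In particular, $\mathcal R_v$ then contains $O(A)$ integer points. It contains $O(P^{3/4})$ points of any sublattice of index $p$, since those points are either collinear or $O(A/p)$ in number.

\begin{lem}\label{lem:annealed}
The restriction of $E-K$ to regular vectors has norm $\ll P/U$.
\end{lem}
\begin{proof}
Fix $u$ and $u'$, at the cost of a factor $U$. The weight $\beta_{p'u}\beta'_{pu'}$ then factors and can be ignored. Divide the slopes $v_1/v_2$ into intervals of length $A/V^2$. Each interval interacts with $O(1)$ others, and the vectors in two interacting intervals lie in $\mathcal R_{v_0}$ for one regular $v_0$. On such a pair of intervals, the form at test vectors $\phi,\phi'$ is
\[
\int_0^1(1-\psi(\theta))\sum_{v,v'}e(\theta\det(v,v'))\Big(\sum_p\phi(v,p)e(-hu'p\theta)\Big)\Big(\sum_{p'}\phi'(v',p')e(hup'\theta)\Big)d\theta.
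\]
By Parseval, it suffices to show that the matrix $(1-\psi(\theta))e(\theta\det(v,v'))$ has norm $\ll A/Q$ for every $\theta$.

On $\mathfrak M(1/2)$ this follows from \eqref{eq:psi}. Otherwise Dirichlet's theorem gives a reduced fraction with $|\theta-j/q|\le q^{-2}$ and $Q<q\le2A/Q$. In the coordinates \eqref{eq:box}, $e(\theta\det)$ is a tensor product of two matrices $e(\pm\theta x_1x_2)$. By the large sieve, its norm is $\ll(X_1+q)(1+X_2/q)\ll A/Q$.
\end{proof}

\subsection{Pruning}
Call a nonzero entry of $E$ an \emph{edge}. It satisfies
\begin{equation}\label{eq:edge}
v_1u'n'-v_1'un=h\sigma.
\end{equation}
This forces $n\ne n'$, so $(un,u'n')=1$. Hence the data $(p,p',u,u',n,n')$ determine at most one orbit of edges.

Call an edge \emph{colliding} if there is $(\tilde u,\tilde u',\tilde n)\in\mathcal U^2\times\mathcal N$, different from $(u,u',n)$, such that
\begin{equation}\label{eq:coll}
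(\tilde u,\tilde u')=1,\qquad\tilde n\equiv n\pmod p,\qquad un(p\tilde u'-p'\tilde u)\equiv\tilde u\tilde n\sigma\pmod{n'},
\end{equation}
or if the same holds with the roles of rows and columns exchanged.

With $\tilde n=n+jp$, the last congruence reads $n(u\tilde u'-\tilde uu')\equiv j\tilde u\sigma\pmod{n'}$. If $u\tilde u'=\tilde uu'$, then $(\tilde u,\tilde u')=(u,u')$ and $j=0$, which is excluded. So $u\tilde u'-\tilde uu'$ is invertible modulo $n'$, and $n$ is determined by the other variables. As $|j|\le N/P$, there are $\ll PU^4N^2$ orbits of colliding edges.

Next we count irregular vectors. For such $v$ there is $1\le w_2\ll VP^{-3/4}$ with $w_2v_1\equiv j\pmod{v_2}$ for some $j\ll AP^{-3/4}$. Since $w_2<n$, we have $(w_2,v_2)\ll U$. So $v_2$ and $w_2$ leave $\ll AP^{-3/4}$ choices of $v_1\bmod v_2$, and there are $\ll U^3N^2P^{-1/2}$ irregular orbits.

Delete every row and column whose vector is irregular, or which contains more than $P^{1/2}$ colliding edges. This deletes $\ll P^{1/2}U^4N^2$ orbits of indices. Then delete the remaining colliding edges from $E$. Call the resulting matrices $E^\circ$ and $K^\circ$. They are invariant under shears, and by Lemma~\ref{lem:annealed} and Schur's test,
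\begin{equation}\label{eq:norm}
\|E^\circ-K^\circ\|\ll P/U+P^{1/2}\ll P/U.
\end{equation}

We check that the deletions are harmless. Any $\mathcal R_v$ contains $O(A+\gcd(v_1,v_2))$ integer points, and $\sum_t|\kappa(t)|\ll Q^3$. So a row or column of $|E|+|K|$ has sum $\ll Q^3(A+\gcd(v_1,v_2))$. This is $\ll Q^3A$ unless $n\mid v_1$, and it is $\ll Q^3V$ for the $O(PU^2N)$ orbits of indices with $n\mid v_1$. The deleted entries, counted once per orbit, therefore have total size $\ll P^{3/2}Q^5N^2$.

In each orbit of entries, $\ll M/(PV)$ members satisfy $p\mid v_1$, $p'\mid v_1'$ and $0<v_1\le8PM$. So the deletions change our form by $O(xP^{1/2}Q^5)$, which is acceptable. We are left with
\[
S^\circ:=\langle F,(E^\circ-K^\circ)F\rangle.
\]

\subsection{Auxiliary primes}
Put
\[
J=\lfloor L^{1-10\eta}\rfloor,\qquad\Delta=J^7,\qquad R=\lceil J\log P\rceil\ll L^{1-6\eta}.
\]
Let $\Theta_J$ be the set of products of $J$ distinct primes from each of $\mathcal P_1,\dots,\mathcal P_7$. Every $\vartheta\in\Theta_J$ has $\Delta$ factorizations $\vartheta=Du$ with $D\in\Theta_{J-1}$ and $u\in\mathcal U$.

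Define matrices $\mathbf E$ and $\mathbf K$ with rows $(v_1,n,\vartheta,p)$ and columns $(v_1',n',\vartheta',p')$. If $\vartheta=Du$ and $\vartheta'=Du'$ with $u,u'\in\mathcal U$ coprime, the entry is that of $E^\circ$, respectively $K^\circ$, at $((v_1,un),p)$ and $((v_1',u'n'),p')$. All other entries are $0$. Let $\mathbf F(v_1,n,\vartheta,p)=\alpha_{v_1/p}\one_{p\mid v_1}$. Then
\begin{equation}\label{eq:lift}
\langle\mathbf F,(\mathbf E-\mathbf K)\mathbf F\rangle=\mathcal DS^\circ,\qquad\mathcal D:=\prod_{i\le7}\binom{|\mathcal P_i|-2}{J-1}\gg\frac{\Delta|\Theta_J|}U.
\end{equation}

The matrix $\mathbf E-\mathbf K$ is a sum over $D$ of submatrices of $E^\circ-K^\circ$, and each index occurs in $\Delta$ of them. By \eqref{eq:norm} and Cauchy--Schwarz, $\|\mathbf E-\mathbf K\|\ll\Delta P/U$. The row and column sums of $|\mathbf E|+|\mathbf K|$ are $\ll\Delta AQ^3$. Both matrices are invariant under $v_1\mapsto v_1+g\vartheta n$, which acts on the $D$th submatrix as the shear by $gD$.

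Put a row in the class $(p,\xi)$ if $p\mid v_1+\xi\vartheta n$, and classify the columns in the same way.

\begin{lem}\label{lem:class}
The rows of $\mathbf E$ in one class have disjoint supports. The rows of $\mathbf K$ in one class form a matrix of norm at most $P^{1/2}$. The same holds for columns. A row class and a column class meet in a submatrix of $\mathbf E-\mathbf K$ of norm at most $2$.
\end{lem}
\begin{proof}
Suppose a column meets a row of the class $(p,\xi)$ in an edge. Reducing \eqref{eq:edge} modulo $p$ and modulo $n'$, and using $\vartheta u'=\vartheta'u$, gives
\[
n(v_1'+\xi\vartheta'n')\equiv hp'\not\equiv0\pmod p,\qquad-v_1'un\equiv h\sigma\pmod{n'}.
\]
Given the column, the triple $(u,u',n)$ determines the row. A second such row would thus give a different triple satisfying \eqref{eq:coll}. This is impossible, because colliding edges were deleted.

For $\mathbf K$, fix a column and one of its $\Delta$ values of $D$. The rows of the class $(p,\xi)$ that meet it correspond to points $v\in\mathcal R_{v'}$ with $p\mid v_1+\xi Dv_2$. There are $O(P^{3/4})$ of these. So column sums within a row class are $\ll\Delta P^{3/4}Q^3/A$, which is less than $1$. By Schur's test, the squared norm of the class is $\ll\Delta^2Q^6P^{3/4}$. The statements for columns are symmetric, and the last claim follows from Schur's test.
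\end{proof}

\subsection{Sampling}\label{sec:sample}
Let $w_0=\Delta P/L$. Give each row and column the weight $w=w_0+\deg$, where $\deg$ is its number of nonzero entries in $\mathbf E$. Put $\mathbf B=w^{-1/2}(\mathbf E-\mathbf K)w^{-1/2}$. Then $\|\mathbf B\|\ll L/U$, and the absolute row and column sums of $\mathbf B$ are at most $P$. By Lemma~\ref{lem:class}, the class norms satisfy $b_1^2\ll1/w_0$ and $b_2\ll1/w_0$. So in Lemma~\ref{lem:sample} we may take
\[
\Lambda\asymp\sqrt{R/(Pw_0)}=P^{-1}\sqrt{RL/\Delta}.
\]

To apply that lemma we localize. The \emph{position} of an index is $v_1/(\vartheta n)$. Indices joined by a nonzero entry have positions differing by $O(A/(U^{J-1}V^2))$. Divide $\mathbb R$ into \emph{windows} of length $1/\Gamma$, where $\Gamma\asymp U^{J-1}V^2/A$ is an integer, so that only equal or adjacent windows interact.

For each $D$, a window corresponds to an interval of slopes of length $\ll2^{7J}A/V^2$, which holds $\ll2^{7J}A$ regular vectors. A window therefore has $\ll U^J2^{7J}AP\le e^R$ nonzero rows and columns.

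The support of $\mathbf F$ has positions in $(0,Y)$, for an integer $Y\asymp PM/(U^JN)$. We have $\Gamma Y\ll x$. Since $M/N\ge Z^6$ and $R\log P\ll L^{1-2\eta}$, also $Y\ge P^{6R}$.

Fix a window in $[0,1)$ and a window interacting with it, and let $B$ be the corresponding block of $\mathbf B$. Translating both windows by $g$ gives the same matrix $B$. After this translation, $\mathbf F$ is supported on the indices with $p\mid v_1+g\vartheta n$, which are exactly those of $B_g$. By Lemma~\ref{lem:sample}, $\|B_g\|\ll\Lambda$ for all but $e^{-5R}Y$ values $0\le g<Y$. Each exceptional block contributes $O(e^{2R})$ to \eqref{eq:lift}. Summing over blocks with Cauchy--Schwarz,
\begin{equation}\label{eq:final}
\mathcal D|S^\circ|\ll\Lambda\sum w\mathbf F^2+xe^{-3R},
\end{equation}
where the sum is over all rows and columns.

Now $|\mathcal N|\ll NL^{-1+2\eta}$. By (ii) and \eqref{eq:lift},
\[
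w_0\sum\mathbf F^2\ll w_0|\Theta_J|P|\mathcal N|\rho M\ll\mathcal DPA\rho xL^{-2+2\eta}.
\]
There are at most $P^2U^2|\mathcal N|^2$ orbits of edges. Along one orbit, \eqref{eq:edge} confines $v_1/p$ to a reduced class modulo $un$, and similarly for columns. So (ii) gives
\[
\sum\deg\cdot\,\mathbf F^2\ll\mathcal DP^2U^2|\mathcal N|^2\rho M/V\ll\mathcal DPA\rho xL^{-2+4\eta}.
\]
As $\sqrt{RL/\Delta}\ll L^{-5/2+32\eta}$, \eqref{eq:final} yields $S^\circ\ll Ax\rho L^{-9/2+36\eta}+x$. This proves Proposition~\ref{prop:bil}. \qed

\section{Proof of Theorem~\ref{thm:main}}
Replacing $h$ by $-h$ if necessary, we may assume $l\le k$. By Lemma~\ref{lem:ss} and summation over the dyadic intervals above $xL^{-3}$ (with $\delta/2$ in place of $\delta$), it suffices to prove
\begin{equation}\label{eq:dyadic}
\#\{x<n\le2x:\Omega(n)=k,\ \Omega(n+h)=l\}=x\pi_k\pi_l\big(H(r)H(s)\Sing_h(r,s)+O(e^{-ck}+1/\LL)\big).
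\end{equation}

\subsection{A model}
Let $\omega_i(d)$ count the distinct primes of $\mathcal I_i$ dividing $d$. As in Ramar\'e's identity, put, for $x<n\le2x$,
\[
G(n)=\sum_{\substack{n=p_1\cdots p_8d\\ p_i\in\mathcal I_i}}\gamma(d),\qquad\gamma(d)=\frac{\one_{\Omega(d)=k-8}}{\prod_i(1+\omega_i(d))}.
\]
Then $0\le G(n)\le\one_{\Omega(n)=k}$. Equality holds on the right if $n$ has a prime factor in every $\mathcal I_i$ and no repeated prime factor in these sets. The number of $n$ with such a repeated factor is negligible. Lemma~\ref{lem:bv} applies to $G$.

Define the finite sum
\[
\mathfrak s(n,y)=\sum_{q\ z\text{-smooth}}\frac{c_q(h)c_q(n)c_q(y)}{\varphi(q)^2}.
\]
It depends on $y$ only through $y_\sm$, and its Euler product shows that $\mathfrak s(n,y)\ll ny/(\varphi(n)\varphi(y))\ll\LL^2$. Let $\varepsilon'$ be an independent copy of $\varepsilon$. At an additive character of conductor $q$, the law of $\varepsilon'(\varepsilon n+h)$ has Fourier coefficient $c_q(n)c_q(h)/\varphi(q)^2$. Hence $\mathfrak s\ge0$, and for $z$-smooth $b$,
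\begin{equation}\label{eq:dens}
\PP((\varepsilon n+h)_\sm=b)=V_z\,\mathfrak s(n,b)/b.
\end{equation}

Divide $(x,2x]$ into $\lceil L^{40}\rceil$ equal intervals $I$. For a function $\Psi$, put
\[
\mathcal T(\Psi)=\sum_nG(n)\Psi(n+h),\qquad\mathcal M(\Psi)=\sum_I\frac1{|I|}\sum_{n,y\in I}G(n)\mathfrak s(n,y)\Psi(y).
\]
We shall show that
\begin{equation}\label{eq:compare}
\mathcal T(\one_{\Omega=l})=\mathcal M(\one_{\Omega=l})+O(x\pi_k\pi_lL^{-\eta/2}).
\end{equation}

\subsection{Type I sums}
\begin{lem}\label{lem:I}
Let $p$ run over $1$ and the primes in $(z,2\sqrt x/Z^3]$, let $b\le Z$ run over $z$-smooth integers, and let $\mathcal J$ run over intervals. Let $\Psi_{p,b,\mathcal J}$ be the indicator of $\{y\in\mathcal J:p\mid y,\ y_\sm=b\}$. Then
\[
\sum_{p,b}\max_{\mathcal J}|(\mathcal T-\mathcal M)(\Psi_{p,b,\mathcal J})|\ll xL^{-38}.
\]
\end{lem}
\begin{proof}
The fundamental lemma \cite[Lem.~6.3]{IK04} gives weights $|\mu_d^\pm|\le1$, supported on $z$-smooth $d\le Z$, such that $\Psi^\pm(y)=\sum_d\mu_d^\pm\one_{pbd\mid y}$ bound $\one_{p\mid y,\,y_\sm=b}$ from above and below, and $\sum_d(\mu_d^+-\mu_d^-)/d\ll\exp(-L^\eta)$.

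By Lemma~\ref{lem:bv}, we may replace $\Psi^\pm(n+h)$ by $\EE\Psi^\pm(\varepsilon n+h)$ with negligible total error. Since $G\le1$, the resulting upper and lower bounds differ by at most
\[
\EE\sum_{n\le2x}(\Psi^+-\Psi^-)(\varepsilon n+h)\ll\frac x{pb}\exp(-L^\eta)+Z,
\]
which is negligible after summation over $p$ and $b$. So is the cost of replacing $\PP(p\mid\varepsilon n+h)$ by $1/p$. By \eqref{eq:dens}, $\mathcal T(\Psi_{p,b,\mathcal J})$ therefore equals
\[
\frac{V_z}{pb}\sum_{n+h\in\mathcal J}G(n)\mathfrak s(n,b)
\]
up to a negligible total error.

The fundamental lemma, applied to $y\in I$, gives the same expression for $\mathcal M(\Psi_{p,b,\mathcal J})$, apart from $O(1)$ intervals $I$ near the endpoints of $\mathcal J$. Those contribute $O(|I|\LL^2/(pb))$.
\end{proof}

\subsection{Proof of \eqref{eq:compare}}
The number of $y\le3x$ with $y_\sm>Z$, or with $y_\ro$ not squarefree, is negligible. For the other $y\asymp x$ we have
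\begin{equation}\label{eq:buch}
\one_{\Omega(y)=l}=\one_{\Omega(y_\sm)=l-1}+\sum_N(\alpha^N*\one_{\mathcal N})(y),\qquad\alpha^N_m=\frac{\one_{\Omega(m)=l-1}-\one_{\Omega(m_\sm)=l-1}}{1+\#\{\varpi\in\mathcal N:\varpi\mid m\}}.
\end{equation}
Here $N\ge z$ runs over powers of $2$, and $\alpha^N$ is restricted to those $m\in(M/4,4M]$ with $m_\sm\le Z$ and no prime factor in $(z,N]$. Indeed, only the interval $(N,2N]$ containing the least prime factor of $y_\ro$ contributes, and it contributes $\one_{\Omega(y)=l}-\one_{\Omega(y_\sm)=l-1}$. Lemma~\ref{lem:I} handles the first term on the right of \eqref{eq:buch}.

\emph{The terms with $N>\sqrt x/Z^3$.} In a nonzero term, $m_\ro$ is a single prime exceeding $N$. So these terms are bounded in total by
\[
\Psi(y)=\#\{\varpi\mid y:\sqrt x/Z^3<\varpi\le4\sqrt x,\ \Omega(y/\varpi)\in\{l-1,l\}\}.
\]
The sum of $1/\varpi$ over this range is $O(L^{-\eta})$. By Lemmas~\ref{lem:ss} and \ref{lem:upper}, both $\mathcal T(\Psi)$ and $\mathcal M(\Psi)$ are $\ll x\pi_k\pi_l\LL^4L^{-\eta}$.

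\emph{The terms with $N\le\sqrt x/Z^3$.} Write $\alpha^N=\bar\alpha+\alpha$, where $\bar\alpha$ is the average of $\alpha^N$ on each set $\{m\in\mathcal C:m_\sm=b\}$. There are $O(L^{30})$ cells $\mathcal C$. So by Lemma~\ref{lem:I}, the functions $\bar\alpha*\one_{\mathcal N}$ contribute $O(xL^{-8})$ in total to $\mathcal T-\mathcal M$. This suffices, as $\pi_k\pi_l\gg L^{-2}$. It remains to treat $f=\alpha*\one_{\mathcal N}$.

Condition (i) of Proposition~\ref{prop:bil} holds by construction. For (ii), note that $\alpha$ is supported on $m$ with $m_\sm\le Z$ and $\Omega(m_\sm)<l$. Since $M/(qm_\sm)\ge Z$ and $q/\varphi(q)\ll1$, the fundamental lemma gives (ii) with
\[
\rho\ll V_z\sum_{\substack{b\ z\text{-smooth}\\ \Omega(b)<l}}\frac1b\ll\pi_l^2L^{1+3\eta}.
\]
To see the last bound when $l\le\LL$, use $\one_{\Omega(b)<l}\le(l/\LL)^{\Omega(b)-l+1}$ and \eqref{eq:pi}. These bound the middle expression by $O(\pi_lL^{3\eta})$, and $\pi_l\gg L^{-1}$. When $l>\LL$, the middle expression is at most $1$, and $\pi_l\gg L^{-1/2}$.

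In $\mathcal T(f)$, split $p_1,\dots,p_8$ into $O(L^{11\eta})$ dyadic boxes, and put $a=p_1\cdots p_8$. For each $d$, the condition $x<ad\le2x$ restricts $a$ to an interval. Fourier expansion removes this condition at the cost of a factor $\log A\ll L^{4\eta}$ and a twist $\beta_a=e(a\theta)$. By Lemma~\ref{lem:upper}(b), $\sum_{d\le2x/A}\gamma(d)^2\ll\pi_k^2L^{1+\eta}x/A$. Cauchy--Schwarz and Proposition~\ref{prop:bil} give
\[
\mathcal T(f)\ll L^{15\eta}\Big(\pi_k^2L^{1+\eta}\frac xA\Big)^{1/2}\big(Ax\pi_l^2L^{-7/2+39\eta}\big)^{1/2}=x\pi_k\pi_lL^{-5/4+35\eta}.
\]
Summed over the $O(L)$ values of $N$, this is $\ll x\pi_k\pi_lL^{-\eta}$.

Finally, consider $\mathcal M(f)$. By the prime number theorem, $\#\{n\in\mathcal N:mn\in I\}$ is $O(|I|/M)$, and it varies by $O(L^{-30}|I|/M)$ on each cell, with $O(1)$ exceptions. Condition (i) then gives $\sum_{y\in I,\,y_\sm=b}f(y)\ll L^{-30}|I|/b$. Hence $\mathcal M(f)\ll xL^{-28}$, and \eqref{eq:compare} follows.

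\subsection{The main term}
We replace $G$ by $\one_{\Omega=k}$ on both sides of \eqref{eq:compare}. By Lemma~\ref{lem:upper}(a), this costs $O(e^{-ck}x\pi_k\pi_l)$ and a negligible term. On the right we also use Lemma~\ref{lem:ss} and the bound $\mathfrak s(n,y)\ll k^2$, which follows from $n/\varphi(n)\le\Omega(n)+1$. The left side becomes the count in \eqref{eq:dyadic}. The right side becomes
\[
\sum_I\frac1{|I|}\sum_{q\ z\text{-smooth}}\frac{c_q(h)}{\varphi(q)^2}\Sigma_k(I,q)\Sigma_l(I,q),\qquad\Sigma_k(I,q):=\sum_{n\in I,\ \Omega(n)=k}c_q(n).
\]
Since $|c_q(h)|\le|h|$ and $\sum_{n\le2x}|c_q(n)|\le2x\tau(q)$, the terms with $q>L^{100}$ contribute $O(xL^{-50})$.

Let $q\le L^{100}$ with $c_q(h)\ne0$. Then $\Omega(q)\le\omega(q)+O(1)$, so $C^{\Omega(q)}\ll q^{1/4}$ for any fixed $C$. For $d\mid q$ and $j=\Omega(d)$, Lemma~\ref{lem:ss} gives
\[
d\,\#\{n\in I:d\mid n,\ \Omega(n)=k\}=|I|\pi_k\prod_{0\le i<j}\Big(r-\frac i\LL\Big)\Big(H(r)+O\Big(\frac{j+1}\LL\Big)\Big).
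\]
Both sides vanish if $j\ge k$. Using $c_q(n)=\sum_{d\mid(q,n)}d\mu(q/d)$, we obtain
\[
\Sigma_k(I,q)=|I|\pi_k\big(H(r)\lambda_r(q)+O(q^{1/4}/\LL)\big),\qquad\lambda_r(q)\ll q^{1/4}.
\]
The same holds for $l$ and $s$. Summing over $q$ and $I$ gives \eqref{eq:dyadic}. \qed

\section{Proof of Corollary~\ref{cor:point}}
Let $X$ be Haar random in $\ZZ_\varpi$, let $v$ be the valuation, and let $0\le r,s<2$. The Fourier coefficient of $r^{v(X)}/\EE r^{v(X)}$ at a character of conductor $\varpi^i$ is $\lambda_r(\varpi^i)/\varphi(\varpi^i)$. So the Euler factor of $\Sing_h(r,s)$ at $\varpi$ is
\[
\frac{\EE\,r^{v(X)}s^{v(X+h)}}{\EE\,r^{v(X)}\ \EE\,s^{v(X)}}.
\]
For even $h$ it is positive, because $X$ and $X+h$ are both units with positive probability. By compactness, $\Sing_h\asymp1$ on $[0,2-\delta]^2$. Theorem~\ref{thm:main} now gives the asymptotic formula, and also the order of magnitude when $\max(k,l)$ exceeds a constant. It gives the upper bound in all cases.

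It remains to prove the lower bound for fixed $k\ge9$ and $l\le k$. By \eqref{eq:compare}, it suffices to show that $\mathcal M(\one_{\Omega=l})\gg x\pi_k\pi_l$. Restrict to $n$ composed of one prime from each $\mathcal I_i$, of $k-9$ primes with $\log\log\varpi\in(5\eta\LL,6\eta\LL]$, and of one further prime. Restrict to $y$ composed of $l-1$ primes with $\log\log\varpi\in(6\eta\LL,7\eta\LL]$ and one further prime.

By the prime number theorem, each $I$ contains $\gg|I|\pi_k$ such $n$ and $\gg|I|\pi_l$ such $y$. For these $G(n)=1$. Also $\mathfrak s(n,y)\gg1$, since $n_\sm$, $y_\sm$ and $h$ are pairwise coprime and $h$ is even. \qed

\section{Proof of Corollary~\ref{cor:tv}}
The entire function $\Sing_h-1$ vanishes when $r=1$ and when $s=1$. So it is $O(|r-1||s-1|)$ on bounded sets. The numbers $\pi_k$ are the probabilities that a Poisson variable of mean $\LL$ equals $k-1$. By Theorem~\ref{thm:main}, the pairs $k,l\le3\LL/2$ therefore contribute
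\[
\ll\Big(\sum_k\pi_k|r-1|\Big)^2+\sum_k\pi_ke^{-ck}+\frac1\LL\ll\frac1\LL
\]
to the distance. By Tur\'an's inequality, the product measure gives mass $O(1/\LL)$ to the remaining pairs. Both measures have total mass $1$, so the joint law does too. \qed

\end{document}
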